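# On the orbits that contain 2D Euler steady states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which orbits of the group of area-preserving diffeomorphisms contain a steady solution of the two-dimensional Euler equation. Choffrut and Šverák proved that, near a nondegenerate steady state without stagnation points, each orbit of vorticities contains exactly one. They left open the case of stagnation points. We settle it for Morse steady states with distinct critical values on simply connected domains: local uniqueness always holds, and local existence holds if and only if there is no saddle. We then show that the failure is global and generic. On any smooth bounded planar domain and on the flat torus, the orbit of a generic smooth function with a saddle contains neither the vorticity nor the stream function of a smooth steady state, and the same is true of its uniform closure. As a consequence, a generic planar magnetic field with an X-point cannot relax to a smooth equilibrium, and Arnold's problem of minimizing the Dirichlet integral on its orbit has no smooth solution.

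## 1 Introduction

Two-dimensional ideal fluids and incompressible perfect conductors both evolve by rearranging a scalar function with area-preserving maps. A first step towards their long-time behavior is to decide which functions can be rearranged into a steady state. This question has been approached through variational principles [1, 2, 18, 19], local analysis [5, 8, 9, 11, 12], and topological obstructions [13, 14, 15].

### 1.1 Orbits and Steady States

Let $\Omega$ be a smooth bounded planar domain or a flat torus. A steady state is a divergence-free field $u$, tangent to $\partial\Omega$, whose vorticity $\omega$ is constant along streamlines. In terms of a local stream function, $u=\nabla^\perp\psi$, $\omega=\Delta\psi$ and
$$\nabla^\perp\psi\cdot\nabla\Delta\psi=0. \tag{1.1}$$
Let $\mathcal X$ be the Fréchet space of smooth functions on $\bar\Omega$ that are locally constant on $\partial\Omega$. The orbit of $f\in\mathcal X$ is
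$$\mathcal O(f)=\{f\circ\Phi:\ \Phi\text{ is an area-preserving diffeomorphism of }\bar\Omega\}.$$
We denote by $\mathcal M\subset\mathcal X$ the set of Morse functions with no critical point on $\partial\Omega$ whose critical values differ from each other and from the boundary values. This set is open and dense.

#### 1.1.1 Orbits of the vorticity

Steady states are the critical points of the kinetic energy on the orbits of $\omega$ [1]. In finite dimensions, a nondegenerate critical point would persist on all nearby orbits. Choffrut and Šverák [5] proved this for the Euler equation by the Nash–Moser theorem, assuming that $\omega$ has no critical point. That assumption forces $\Omega$ to be an annulus. They pointed out that their tame estimates break down at an elliptic point, and that hyperbolic points might change the picture itself.

**Question 1.1.** Does the local one-to-one correspondence between steady states and orbits survive in the presence of stagnation points?

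Danielski and Shnirelman [9] described the steady flows with analytic streamlines near a circular flow with one elliptic point. Ginzburg and Khesin [14] found a sign obstruction that excludes steady states from certain orbits. Izosimov and Khesin [15] characterized, by sign conditions, the Morse orbits that contain a steady state for *some* Riemannian metric. Here the metric is fixed.

#### 1.1.2 Orbits of the stream function

Equation (1.1) also governs planar magnetostatic equilibria $B=\nabla^\perp\psi$. In a perfect conductor it is $\psi$ that is transported, and equilibria are the critical points of $\int|\nabla\psi|^2$ on $\mathcal O(\psi)$. Arnold [2] posed the problem of minimizing this integral. When the function has a saddle, the minimizer is expected to be singular [3, Chapter III]. The same expectation underlies the work of Syrovatskii [24], Parker [22] and Moffatt [19] on singular currents.

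**Question 1.2.** Can a typical planar magnetic field with a saddle relax to a smooth equilibrium?

Weak equilibria with prescribed topology were constructed in [18], and obstructions to smooth deformations of a slab with a resonant surface were found in [23]. In three dimensions, Enciso and Peralta-Salas [13] showed that a locally generic field is not equivalent to any smooth equilibrium. Their obstruction relies on a dense set of nondegenerate periodic orbits, which cannot occur for a planar divergence-free field.

### 1.2 Main Results

Let $\Omega$ be simply connected and let $\Delta^{-1}$ be the Dirichlet inverse. Let $\bar\omega\in\mathcal M$ be steady, and assume that $\bar\psi=\Delta^{-1}\bar\omega$ is a Morse function with no critical point on $\partial\Omega$. Then $\nabla\bar\omega=M\nabla\bar\psi$, where $M$ is bounded and constant on streamlines. Let $\mathbb P$ denote the time average over closed streamlines.

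**Definition 1.3.** Such a steady state is *nondegenerate* if the equation
$$\Delta\phi=M(1-\mathbb P)\phi \tag{1.2}$$
has no nonzero solution in $H^2\cap H^1_0$.

This is the counterpart of the transversality condition (ND2) of [5]. Our first theorem answers Question 1.1 for these states.

**Theorem 1.4.** *Let $\bar\omega$ be nondegenerate. There are $\delta>0$ and a $C^2$ neighborhood $\mathcal W$ of $\bar\omega$ in $\mathcal X$ with the following properties. For $f\in\mathcal W$, consider the steady vorticities $\omega=f\circ\Phi$ such that $\Phi$ is an area-preserving homeomorphism and $\|\omega-\bar\omega\|_{C^{1/2}}<\delta$.*

1. *For every $f\in\mathcal W$ there is at most one.*
2. *If $\bar\omega$ has no saddle, there is exactly one. It is smooth and belongs to $\mathcal O(f)$.*
3. *If $\bar\omega$ has a saddle, there is $h\in C_c^\infty(\Omega)$ such that $f=\bar\omega+\epsilon h$ has none for all small $\epsilon\ne0$.*

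**Remark 1.5.** Arnold's condition $M>0$ implies nondegeneracy, since (1.2) gives $\int|\nabla\phi|^2+\int M|(1-\mathbb P)\phi|^2=0$. Elgindi and Huang [11] found Morse solutions of $\Delta\psi=1+\lambda\psi$, $\lambda>0$, on Neumann ovals, with one saddle and two minima on the $x$-axis. Their two minimum values become distinct after a small deformation of the boundary chosen so that the first variation of $\psi$ is $e^{\sqrt\lambda x}$. Thus part (3) applies to some Arnold-stable states.

The second theorem needs no reference state and covers both kinds of orbit. Let $\mathcal M_\times$ be the open set of functions in $\mathcal M$ that have a saddle. On the torus, and on domains with at least two holes, $\mathcal M_\times=\mathcal M$. A bar over an orbit denotes closure in the uniform norm.

**Theorem 1.6.** *Let $\Omega$ be a smooth bounded planar domain or a flat torus. For every $f$ in a residual subset of $\mathcal M_\times$, no $C^\infty$ steady state has its vorticity or its stream function in $\overline{\mathcal O(f)}$.*

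This gives a negative answer to Question 1.2, whichever incompressible relaxation process is used.

**Corollary 1.7.** *Let $f$ belong to this residual set.*

1. *If $f_j\in\mathcal O(f)$ and $\nabla^\perp f_j$ converges weakly in $L^2$, the limit is not a smooth magnetostatic equilibrium.*
2. *The Dirichlet integral does not attain its infimum on $\mathcal O(f)$, and it has no smooth minimizer on $\overline{\mathcal O(f)}$.*
3. *For an Euler solution with initial vorticity $f$, the vorticity does not converge uniformly to that of a smooth steady state along any sequence of times.*

### 1.3 Discussion

The two theorems detect different obstructions. In Theorem 1.4 the obstruction is the area enclosed by a loop of the separatrix, and it is visible at Hölder regularity. In Theorem 1.6 we must allow degenerate steady states, and we use invariants of arbitrarily high order. The proof involves only a neighborhood of one separatrix.

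Theorem 1.6 therefore excludes $C^\infty$ equilibria but does not identify the singularity that replaces them. In particular, we do not prove that current sheets form.

**Question 1.8.** For generic $f\in\mathcal M_\times$, does every minimizer of the Dirichlet integral on $\overline{\mathcal O(f)}$ have unbounded current?

### 1.4 Main conceptual and technical ideas

#### 1.4.1 Solving along the unknown streamlines

Our starting point is the method of Elgindi and Huang [11], based on a quasilinearization that they credit to Drivas, Elgindi and Ginsberg. They integrate the transport equation along the streamlines of the *perturbed* flow and allow a separate profile on each family of streamlines. The two derivatives gained by elliptic inversion then permit a Schauder fixed point argument.

In [11] the free constant on each streamline is fixed by a zero-mean condition. We fix it by the orbit. On each family $e$ of streamlines this gives
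$$\Delta\psi(x)=W_e\big(V[\psi](x)\big), \tag{1.3}$$
where $V[\psi](x)$ is the area enclosed by the streamline through $x$, and the orbit determines $W_e$. For a single family, this relation and the smoothing in it appear in [5], and related equations occur in plasma physics [20]. Solving (1.3) for $\psi$ requires no tame estimate at an elliptic point.

#### 1.4.2 The gain of derivatives as an obstruction

In a steady state $\omega$ and $\psi$ have the same level curves. The invariants of this foliation can therefore be computed from the smoother function $\psi$. A perturbation concentrated near a separatrix changes them by more than the response of $\psi$ can account for.

#### 1.4.3 Three profiles with one Taylor series

Three families of streamlines meet at a saddle. Their profiles may differ, as in [11], but in a smooth steady state they share one Taylor series. We compute the leading part of the map from profiles to areas by a Mellin transform, in the manner of Kondrat'ev [17]. It is invertible, and on the difference of the two lobes it is the inverse of a differential operator. This prevents the areas of the two lobes from having independent expansions.

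### 1.5 Outline of the paper

Section 2 proves Theorem 1.4. Section 3 proves an a priori estimate near a separatrix and deduces Theorem 1.6 and Corollary 1.7. The appendix collects the facts about level curves used in both sections. Throughout, $\oint\cdot\,d\sigma$ is the integral over a closed level curve of a function $g$ with respect to $d\sigma=ds/|\nabla g|$, and $T=\oint d\sigma$ is the period.

## 2 On the orbits near a nondegenerate steady state

In this section $\Omega$ is simply connected and $\bar\omega$ is nondegenerate. We call $(f,\omega)$ a *$\delta$-pair* if $f\in\mathcal X$, $\omega=f\circ\Phi$ is steady for some area-preserving homeomorphism $\Phi$, and
$$\|f-\bar\omega\|_{C^2}<\delta,\qquad \|\omega-\bar\omega\|_{C^{1/2}}<\delta .$$
We write $\psi=\Delta^{-1}\omega$. Theorem 1.4 will follow from two propositions.

**Proposition 2.1.** *For every $\theta>0$ there is $\delta>0$ with the following property. If $(f,\omega)$ and $(\tilde f,\tilde\omega)$ are $\delta$-pairs, and $f=\tilde f$ outside the $\delta$-neighborhood of the separatrices of $\bar\omega$, then*
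$$\|\tilde\psi-\psi\|_{C^1}\le\theta\|\tilde f-f\|_{L^\infty}.$$

**Proposition 2.2.** *Suppose that $\bar\omega$ has no saddle, and let $\delta>0$. Every $f\in\mathcal X$ sufficiently close to $\bar\omega$ in $C^2$ belongs to a $\delta$-pair $(f,\omega)$ with $\omega\in\mathcal O(f)$.*

### 2.1 A comparison estimate

Each of $\bar\psi,\bar\omega$ is constant on the components of the level sets of the other. So they have the same level components and the same critical points. These components form a tree, the Reeb graph, whose vertices are the extrema, the separatrices and $\partial\Omega$.

Each component contains at most one critical point. Hence a function $g$ that is constant on $\partial\Omega$ and $C^2$-close to $\bar\psi$ or $\bar\omega$ has canonically the same tree. For an edge $e$, let $a_e[g](t)$ be the area enclosed by the curve $\{g=t\}$ of that edge, so that $|a_e[g]'|=T$.

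**Lemma 2.3.** *For small $\delta$, any two $\delta$-pairs satisfy*
$$\|\tilde\omega-\omega\|_{L^\infty}\le Cd,\qquad d:=\|\tilde\psi-\psi\|_{L^\infty}+\|\tilde f-f\|_{L^\infty}.$$

*Proof.* By Schauder estimates, $\psi$ is $C^2$-close to $\bar\psi$. A level component of $\omega$ is a union of level components of $\psi$. It has empty interior, so it projects to a single point of the tree of $\psi$. Thus $\omega$ and $\psi$ have the same level components, and $\Phi$ induces an isomorphism between the trees of $\psi$ and $f$. The values of $\bar\omega$ at the vertices are distinct, so this isomorphism is the canonical one. On each edge we obtain
$$\omega=F_e(\psi),\qquad a_e[\psi]=a_e[f]\circ F_e. \tag{2.1}$$

Regard the periods of $\psi$ and $f$ as functions of the enclosed area $a$. Both are comparable to $|\log|a-a_v||$ near an end $a_v$ that corresponds to a saddle, and to $1$ elsewhere. Hence $C^{-1}\le|F_e'|\le C$. The same statements hold for the second pair.

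Now let $g,\tilde g$ be close to the same one of $\bar\psi,\bar\omega$, with $\|g-\tilde g\|_{L^\infty}\le d$. Along the segment from $g$ to $\tilde g$, the value at each vertex moves by at most $d$. Suppose that $t$ lies in the range of $\tilde g$ on $e$, at distance more than $2d$ from its ends. Then the curve of level $t$ moves by an isotopy inside the annulus $\{|g-t|\le d\}$ of that edge. Therefore
$$a_e[\tilde g](t)=a_e[g](t^*)\quad\text{for some }|t^*-t|\le d. \tag{2.2}$$

Let $x$ lie on the edge $e$ of $\tilde\psi$, and put $t=\tilde\psi(x)$. Suppose first that $t$ is at distance at least $C_1d$ from the ends, where $C_1$ is large. Using (2.2), (2.1) and (2.2) again, we get
$$a_e[\tilde\psi](t)=a_e[\psi](t^*)=a_e[f](F_e(t^*))=a_e[\tilde f](\tau),\qquad |\tau-F_e(t^*)|\le d.$$
By (2.1), $\tilde\omega(x)=\tau$. The point $x$ also lies on the edge $e$ of $\psi$, so $\omega(x)=F_e(\psi(x))=\tau+O(d)$.

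Suppose next that $t$ is within $C_1d$ of the value at a vertex $v$. The monotonicity of $\tilde F_e$ and the first case give $\tilde\omega(x)=f(v)+O(d)$. Since $x$ is close to the component $v$, we also have $|\omega(x)-f(v)|\le C|\psi(x)-\psi(v)|\le Cd$. ∎

### 2.2 Proof of Proposition 2.1

Define
$$L_g\phi(x)=\oint\big(\phi(x)-\phi\big)\,d\sigma,$$
where the integral is over the level curve of $g$ through $x$. By (A.1), on regular curves,
$$\frac{d}{d\lambda}V[g+\lambda\phi]=\pm L_{g+\lambda\phi}\,\phi, \tag{2.3}$$
with the plus sign when $g$ increases outwards. If $\bar W_e$ is the inverse of $a_e[\bar\omega]$, then $\bar\omega=\bar W_e(V[\bar\psi])$ and
$$\pm\bar W_e'(V[\bar\psi])\,L_{\bar\psi}=M(1-\mathbb P). \tag{2.4}$$

Suppose that the proposition fails for some $\theta$ along a sequence $\delta_j\to0$. Set
$$\phi_j=\frac{\tilde\psi_j-\psi_j}{\|\tilde\psi_j-\psi_j\|_{C^1}}.$$
By Lemma 2.3, $\Delta\phi_j$ is bounded in $L^\infty$. A subsequence converges in $C^1$, and weakly in $H^2$, to some $\phi\in H^2\cap H_0^1$ with $\|\phi\|_{C^1}=1$.

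Fix $x$ on a regular closed streamline of $\bar\psi$ in $\Omega$. For large $j$, the functions $f_j$ and $\tilde f_j$ agree near that streamline. So $a_e[f_j]$ and $a_e[\tilde f_j]$ have a common local inverse $W_j$, which converges to $\bar W_e$ in $C^1$. By (2.1),
$$\tilde\omega_j(x)-\omega_j(x)=W_j(V[\tilde\psi_j](x))-W_j(V[\psi_j](x)).$$
Equations (2.3) and (2.4) now give $\Delta\phi_j(x)\to M(1-\mathbb P)\phi(x)$. By bounded convergence, $\phi$ solves (1.2). This contradicts nondegeneracy. ∎

### 2.3 Construction of the steady state when there is no saddle

We now prove Proposition 2.2. The function $\bar\psi$ has exactly one critical point, and after a change of sign it is a minimum.

**Lemma 2.4.** *Let $\psi$ vanish on $\partial\Omega$ and be $C^2$-close to $\bar\psi$. Let $r$ be the distance to its critical point. Then*
$$|\nabla V[\psi]|\le C,\qquad |L_\psi\phi|\le Cr\|\phi\|_{C^1},\qquad |\nabla L_\psi\phi|\le C\|\phi\|_{C^1}.$$
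*If moreover $\psi\in C^k(\bar\Omega)$ with $k\ge2$, then $V[\psi]\in C^{k-1,1}(\bar\Omega)$.*

*Proof.* On the level curve through $x$ we have $|\nabla\psi|\sim r$, $T\sim1$ and $|\phi-\phi(x)|\le Cr\|\phi\|_{C^1}$. Since $\nabla V[\psi]=T\nabla\psi$, the first two bounds follow. With $Y=\nabla\psi/|\nabla\psi|^2$, formula (A.1) gives
$$\nabla L_\psi\phi(x)=T\nabla\phi(x)-\nabla\psi(x)\oint\big(Y\cdot\nabla\phi+(\phi-\phi(x))\operatorname{div}Y\big)\,d\sigma .$$
The third bound follows from $|Y|\le Cr^{-1}$ and $|\operatorname{div}Y|\le Cr^{-2}$.

Away from the critical point, $V[\psi]$ is $C^k$ by Lemma A.1. Move that point to the origin and normalize $\psi(0)=0$. Let $P$ be the Taylor polynomial of $\psi$ of degree $k$. By the Morse lemma, $a[P](t)$ is smooth up to $t=0$.

On a fixed annulus, $\ell^{-2}(\psi-P)(\ell\,\cdot)$ is $o(\ell^{k-2})$ in $C^k$ as $\ell\to0$. By Lemma A.1, the function $b=a[\psi]-a[P]$ satisfies $|b^{(i)}(t)|\le Ct^{k/2-i}$ for $i\le k$. The derivatives of $b(\psi)$ of order $i\le k$ are therefore $O(r^{k-i})$. Hence $V[\psi]=a[P](\psi)+b(\psi)$ is $C^{k-1,1}$. ∎

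*Proof of Proposition 2.2.* Write $f=W(V[f])$. The function $W$ is smooth on $[0,|\Omega|]$, and $|W'|$ is the reciprocal of the period of $f$. As $f\to\bar\omega$ in $C^2$, we have $W\to\bar W$ in $C^1$. Near the critical point this follows by rescaling, because the rescaled functions are $C^2$-close to a fixed definite quadratic form.

We solve (1.3) with $\psi=\bar\psi+\phi$. Put $\psi_\lambda=\bar\psi+\lambda\phi$ and $\mathcal L=\Delta-M(1-\mathbb P)$. By (2.3) and (2.4), the equation is $\mathcal L\phi=\mathcal N(\phi)$, where
$$\mathcal N(\phi)=(W-\bar W)(V[\psi])+\int_0^1\Big(\bar W'(V[\psi_\lambda])L_{\psi_\lambda}-\bar W'(V[\bar\psi])L_{\bar\psi}\Big)\phi\,d\lambda .$$
By Lemma 2.4, $\mathcal L$ is a compact perturbation of the Dirichlet Laplacian from $C^{2,1/2}$ to $C^{1/2}$. It is injective by nondegeneracy, and hence invertible.

Let $\|\phi\|_{C^{2,1/2}}\le\varrho$. By Lemma 2.4, the first term of $\mathcal N$ has Lipschitz norm $O(\|W-\bar W\|_{C^1})$, and the second has Lipschitz norm $O(\varrho)$. The second term is also $o(\varrho)$ in $L^\infty$. Indeed, within distance $r_0$ of the critical point of $\bar\psi$ it is $O((r_0+\varrho)\varrho)$, and elsewhere the level curves of $\psi_\lambda$ converge in $C^1$ to those of $\bar\psi$. By interpolation,
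$$\|\mathcal N(\phi)\|_{C^{1/2}}\le C\|W-\bar W\|_{C^1}+o(\varrho).$$

Fix $\varrho$ small and then take $f$ close to $\bar\omega$. The map $\mathcal L^{-1}\mathcal N$ preserves the ball of radius $\varrho$. It is continuous and compact, since $\mathcal N$ is continuous into $L^\infty$ and bounded in the Lipschitz norm. Schauder's theorem gives a solution.

The vorticity $\omega=W(V[\psi])$ is steady, and $\|\omega-\bar\omega\|_{C^{1/2}}\le C\varrho<\delta$. If $\psi\in C^k$, Lemma 2.4 gives $\omega\in C^{k-1,1}$, and so $\psi\in C^{k+1}$. Thus $\psi$ is smooth.

Finally, near a nondegenerate extremum of a smooth function there are area-preserving coordinates in which the function is radial [6]. For $g=\psi$ and $g=f$, continue these coordinates by action-angle variables. This gives area-preserving diffeomorphisms of $\bar\Omega$ onto a disc that carry $V[g]$ to $\pi|x|^2$. Composing them, we get $V[\psi]=V[f]\circ\Phi$, so $\omega=f\circ\Phi\in\mathcal O(f)$. ∎

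### 2.4 Conclusion of the proof of Theorem 1.4

Part (1) is Proposition 2.1 with $\tilde f=f$. Part (2) then follows from Proposition 2.2.

For part (3), fix a saddle $x_0$ and one loop of its separatrix. Let $\tilde\psi=\bar\psi+\phi$ be $C^2$-close to $\bar\psi$, and put $d=\|\phi\|_{C^1}$. For $0\le\lambda\le1$, the saddle of $\bar\psi+\lambda\phi$ is within $Cd$ of $x_0$, and its value is $\bar\psi(x_0)+\lambda\phi(x_0)+O(d^2)$. So the loop moves by an isotopy inside the part of
$$\{|\bar\psi-\bar\psi(x_0)|\le Cd\,(|x-x_0|+d)\}$$
that lies near the original separatrix. There $|\nabla\bar\psi|\sim|x-x_0|$, so this part has area $O(d)$. The area enclosed by the loop therefore changes by at most $C_0\|\phi\|_{C^1}$, where $C_0$ depends only on $\bar\psi$.

Near a regular point of the loop, choose area-preserving coordinates $(\sigma,\tau)$ with $\tau=\bar\omega-\bar\omega(x_0)$. Fix a bump function $0\le\beta(\sigma)\le1$ with integral $\beta_0>0$. Let $\delta$ be given by Proposition 2.1 for $\theta=\beta_0/(2C_0)$. Set $h=\beta(\sigma)\chi(\tau)$, where $0\le\chi\le1$, $\chi=1$ near $0$, and $h$ is supported within distance $\delta$ of the loop.

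For small $\epsilon$, the loop of $\tilde f=\bar\omega+\epsilon h$ is $\tau=-\epsilon\beta(\sigma)$ in these coordinates. The area it encloses has changed by exactly $|\epsilon|\beta_0$. If $(\tilde f,\tilde\omega)$ were a $\delta$-pair, then by (2.1) the loops of $\tilde\psi$ and $\tilde f$ would enclose equal areas. Comparison with the pair $(\bar\omega,\bar\omega)$ would give
$$|\epsilon|\beta_0\le C_0\|\tilde\psi-\bar\psi\|_{C^1}\le|\epsilon|\beta_0/2,$$
which is impossible for $\epsilon\neq0$. ∎

## 3 Generic orbits with a saddle

A *separatrix* of a smooth function $g$ is a compact interior component of a level set $\{g=c\}$ that contains exactly one critical point, a nondegenerate saddle. It is a figure eight, and the nearby level curves form three families. The families $e=1,2$ follow one loop each and lie on the same side of $c$. The family $e=0$ follows both loops.

We *normalize* $g$ by replacing it with $\pm(g-c)$, so that the levels $t$ are positive for $e=1,2$ and negative for $e=0$. The *area function* $B_e(t)$ is the signed area between the separatrix and the curve of level $t$ in the family $e$. Thus $B_e'=T$. By Lemmas A.1 and A.2, it has an asymptotic expansion
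$$B_e(t)\sim q_e(t)\log|t|+b_e(t), \tag{3.1}$$
where $q_e,b_e$ are formal power series without constant term.

**Definition 3.1.** A *$\Lambda$-bounded steady separatrix* is a smooth solution $\psi$ of (1.1) on a compact connected set $U\subset\Omega$ with the following properties. We have $|\psi|\le1/\Lambda$ in $U$, with equality on $\partial U$. The set $\{\psi=0\}$ is a normalized separatrix with saddle $x_0$. Finally,
$$\|\psi\|_{C^5(U)}\le\Lambda,\qquad|\nabla\psi|\ge\Lambda^{-1}\operatorname{dist}(\cdot,x_0).$$

In this situation $\omega=F_e(\psi)$ on each family. The profile $F_0$ joins smoothly to $F_1$ across the first loop and to $F_2$ across the second. Hence
$$F_0,\ F_1,\ F_2\ \text{ have the same Taylor series at }0. \tag{3.2}$$
Their $C^3$ norms are bounded in terms of $\Lambda$.

We consider a sequence of $\Lambda$-bounded steady separatrices and suppress the index $j$. *Unless we say that $j$ is fixed, all bounds are uniform in $j$*, and they hold for $t$ in a small interval independent of $j$. We use two classes of sequences.

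- We write $g\in\mathcal R^s$ if $|(t\partial_t)^kg|\le C_k|t|^s$ for every $k$.
- We write $g\in\mathcal P$ if $g=p_1(t)+p_2(t)\log|t|$, with polynomials of bounded degrees and coefficients.

Interpolation on unit intervals in the variable $\log|t|$ gives
$$g\in\mathcal R^{-1}\ \text{ and }\ g=O(|t|^s)\quad\Longrightarrow\quad g\in\mathcal R^{s'}\ \text{ for all }s'<s. \tag{3.3}$$

The main estimate of this section is the following.

**Proposition 3.2.** *Let $N\ge4$ be an integer and $\epsilon=\frac1{10(N+1)}$. Let $B_e$ be the area functions of $\psi$ (Case I) or of $\omega$ (Case II). In Case II assume that $|F_e'|\ge1/\Lambda$. Suppose that*
$$B_e\in\mathcal P+\mathcal R^{N-\epsilon},\qquad e=0,1,2, \tag{3.4}$$
*and that the coefficients of $q_e$ up to order $N$ are bounded. Then the coefficient of $t^N$ in $b_1-b_2$ is bounded.*

In both cases we denote the area functions of $\psi$ by $A_e$. In Case II the normalized vorticity is $G_e(\psi)$, where $G_e=\pm(F_e-F_e(0))$. We then have $G_e'\sim1$ and
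$$B_e\circ G_e=A_e. \tag{3.5}$$

### 3.1 Regularity across the streamlines

**Lemma 3.3.** *Under the hypotheses of Proposition 3.2, $F_e\in\mathcal R^0$.*

*Proof.* Write $\nabla\psi=e^\rho(\cos\vartheta,\sin\vartheta)$ and $X=\nabla^\perp\psi\cdot\nabla$. We first show that $X^k\rho$ and $X^k\vartheta$ are bounded for each $k\ge1$. This is the known regularity of streamlines [7, 21], applied at every scale.

Near a point at distance $r$ from the saddle, rescale lengths by $r$ and $\psi$ by $r^2$. This leaves $X$ unchanged. On a ball of fixed size, the rescaled function has bounded $C^5$ norm and gradient comparable to $1$. After a rotation its level curves are graphs $y_2=h(y_1,\tau)$, and
$$(1+h_1^2)h_{\tau\tau}-2h_1h_\tau h_{1\tau}+h_\tau^2h_{11}+F(r^2\tau)h_\tau^3=0 .$$
This equation is uniformly elliptic, and differentiation in $y_1$ does not fall on $F$. By induction, interior Schauder estimates bound every $\partial_{y_1}^kh$ in $C^{2,1/2}$. Since $X=-h_\tau^{-1}\partial_{y_1}$, the claim follows.

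Next set
$$\mu=\frac{\psi}{|\nabla\psi|^2},\qquad Z=\mu\nabla\psi\cdot\nabla,\qquad\gamma=\mu(2X\vartheta-\omega).$$
The function $\mu$ is bounded, and $Z$ acts on functions of $t=\psi$ as $t\partial_t$. Taking the divergence and the curl of $\nabla\psi$, and using (A.1), we find
$$Z\rho=\mu(\omega-X\vartheta),\qquad Z\vartheta=\mu X\rho,\qquad[Z,X]=-\gamma X,$$
$$X\mu=-2\mu X\rho,\qquad Z\mu=\mu(1-2Z\rho),\qquad t\partial_t\oint g\,d\sigma=\oint(Z+\gamma)g\,d\sigma .$$
It follows by induction that, for $k\ge1$, the operator $(Z+\gamma)^k$ maps each of $1$, $\mu$ and $\mu X\vartheta$ to $\mu$ times a polynomial in
$$\mu,\qquad X^i\rho,\ X^i\vartheta\quad(i\ge1),\qquad Z^i\omega\quad(i<k). \tag{3.6}$$
Also $\oint|\mu|\,d\sigma\sim1$, as one sees from $\int_0^\infty|t|(x^2+t^2/x^2)^{-1}dx/x=\pi/4$ in Morse coordinates.

In Case I, (3.4) gives $tT'\in\mathcal R^0$. The identity $tT'=\oint\gamma\,d\sigma$ reads
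$$F_e\oint\mu\,d\sigma=2\oint\mu X\vartheta\,d\sigma-tT'.$$
If $(t\partial_t)^iF_e$ is bounded for $i<k$, then the quantities (3.6) are bounded. So the first $k$ derivatives $(t\partial_t)^i$ of both integrals are bounded, and hence so is $(t\partial_t)^kF_e$.

In Case II, (3.5) gives $G_e'=T/B_e'(G_e)$. In particular $B_e'\ge c>0$, and $tB_e''\in\mathcal R^0$ by (3.4). Suppose that $(t\partial_t)^iG_e'$ is bounded for $i<k$. Then, for $i\le k$, we have $|(t\partial_t)^iG_e|\le C|G_e|$ and, by (3.6), $|(t\partial_t)^iT|\le CT$. Hence $(t\partial_t)^kG_e'$ is bounded. ∎

### 3.2 The model problem at the saddle

Choose linear coordinates centered at the saddle in which
$$\psi=xy+O(r^3),\qquad\Delta=a_0(\partial_x^2+2\kappa\partial_x\partial_y+\partial_y^2).$$
Here $r$ is the distance to the origin. The area element is $J\,dx\,dy$, and $a_0$, $J$, $1-|\kappa|$ are all comparable to $1$. Family 1 corresponds to the quadrant $x,y>0$, family 2 to $x,y<0$, and family 0 to the other two quadrants. We write $t=xy$ and
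$$\langle w\rangle(x,y)=\int_{\mathbb R}w(e^\sigma x,e^{-\sigma}y)\,d\sigma .$$

On functions that are constant on each quadrant, define a linear map $\Sigma_z$ by
$$\Sigma_z1=-\tan^2\!\tfrac{\pi z}2\,\operatorname{sgn}(xy),\qquad\Sigma_z\operatorname{sgn}(xy)=-\cot^2\!\tfrac{\pi z}2,$$
$$\Sigma_z\operatorname{sgn}x=\operatorname{sgn}y,\qquad\Sigma_z\operatorname{sgn}y=\operatorname{sgn}x .$$
Set
$$Q_z=\frac{c_++c_-}2\,\Sigma_z+\frac{c_+-c_-}2,\qquad c_\pm=\int_{\mathbb R}\frac{d\sigma}{2\cosh2\sigma\pm2\kappa}.$$
Since $\Sigma_z^2=1$, we have $Q_z^{-1}=(c_+c_-)^{-1}(Q_z-c_++c_-)$. Both $Q_z$ and $Q_z^{-1}$ are holomorphic off the integers and bounded at any positive distance from them.

They preserve the functions that take equal values on the two quadrants of family 0. We identify such a function with a triple $v=(v_0,v_1,v_2)$. Since $\Sigma_z$ fixes $\operatorname{sgn}x+\operatorname{sgn}y$,
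$$(Q_zv)_1-(Q_zv)_2=c_+(v_1-v_2). \tag{3.7}$$

**Lemma 3.4.** *Let $s>2$, $2s\notin\mathbb Z$, $\operatorname{Re}z=s$ and $|v|\le1$. The equation $\Delta\phi=v|xy|^z$ has a unique solution $\phi=\phi_{z,v}$ that is homogeneous of degree $2z+2$. It is $C^{s+2}$ away from the origin. If $\chi\in C_c^\infty$ equals $1$ near the origin, then on each quadrant*
$$\langle\chi\phi\rangle=\frac{Q_zv}{a_0(z+1)^2}\,t|t|^z+p(t)+O(|t|^{s+2}), \tag{3.8}$$
*where $p$ is a polynomial of degree less than $s+2$. All bounds grow at most polynomially in $|z|$.*

*Proof.* In Euclidean polar coordinates, $\phi=r^{2z+2}\Theta$, where $\Theta''+(2z+2)^2\Theta$ is a given $C^s$ function on the circle. The number $(2z+2)^2$ stays away from the squares of integers. This proves the first assertions.

By homogeneity,
$$(t\partial_t-z-1)\langle\chi\phi\rangle=\tfrac12\big\langle\phi\,(x\partial_x+y\partial_y)\chi\big\rangle .$$
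The integrand on the right is supported in an annulus, so the right side is $C^{s+2}$ up to $t=0$. Expanding it and integrating, we obtain (3.8) with some coefficient $m$ in front of $t|t|^z$. It remains to compute $m$.

Let $n=\lceil s\rceil$, $\square=\partial_x\partial_y$ and $w=\square^{n+1}\phi$. Near a nonzero point of the $x$-axis, every $x$-derivative of $v|xy|^z$ is $C^s$, so every $x$-derivative of $\phi$ is $C^{s+2}$. The analogous statement holds on the $y$-axis. Hence $\partial_x^i\partial_y^k\phi$ is bounded on annuli for $i,k\le n+1$.

In particular $|w|\le Cr^{2(s-n)}$, where $-1<s-n<0$. So $\langle w\rangle$ converges and is a multiple of $|t|^{z-n}$ on each quadrant. Since $\square$ commutes with $\langle\cdot\rangle$, we have $\square^{n+1}\langle\chi\phi\rangle=\langle w\rangle+O(1)$. Test this identity against bump functions of $t/\delta$ and let $\delta\to0$. On the open quadrants we obtain
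$$\square^{n+1}(m\,t|t|^z)=\langle w\rangle. \tag{3.9}$$

Put $g=\square^n(v|xy|^z)$. It is a combination of the products $x_\pm^{z-n}y_\pm^{z-n}$, so both $g$ and its Fourier transform $\mathcal Fg$ are locally integrable. From $\Delta w=\square g$ we get
$$\mathcal Fw=\frac{\xi_1\xi_2}{a_0(\xi_1^2+2\kappa\xi_1\xi_2+\xi_2^2)}\,\mathcal Fg .$$
Homogeneity excludes an extra term supported at $\xi=0$.

The function $g$ is invariant under $(x,y)\mapsto(e^\sigma x,e^{-\sigma}y)$. Integrate in $\sigma$, using dominated convergence on both sides of the Fourier transform. The multiplier becomes $c_+/a_0$ where $\xi_1\xi_2>0$, and $-c_-/a_0$ where $\xi_1\xi_2<0$.

The multiplier $\operatorname{sgn}(\xi_1\xi_2)$ is the operator $-\mathcal H_x\mathcal H_y$, where $\mathcal H$ is the Hilbert transform. For $-1<\operatorname{Re}\zeta<0$,
$$\mathcal H|x|^\zeta=-\tan\tfrac{\pi\zeta}2\,\operatorname{sgn}(x)|x|^\zeta,\qquad\mathcal H\big(\operatorname{sgn}(x)|x|^\zeta\big)=\cot\tfrac{\pi\zeta}2\,|x|^\zeta .$$
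So $-\mathcal H_x\mathcal H_y$ acts on the coefficients of $|xy|^\zeta$ as $\Sigma_\zeta$. Finally,
$$\square(v|t|^z)=z^2\operatorname{sgn}(t)\,v|t|^{z-1},\qquad\Sigma_{z-1}(\operatorname{sgn}(t)v)=\operatorname{sgn}(t)\,\Sigma_zv.$$
Therefore $\langle w\rangle=a_0^{-1}\square^n\big((Q_zv)|t|^z\big)$. Comparison with (3.9) gives $(z+1)^2m=Q_zv/a_0$. ∎

### 3.3 Expansion of the area functions

Let $s_*$ be the supremum of those $s$ for which some bounded sequence of polynomials $p$ satisfies $F_e-p=O(|t|^s)$ for $e=0,1,2$. By (3.2) and the $C^3$ bound, $s_*\ge3$.

Fix $s\in(2,s_*)$ with $2s\notin\mathbb Z$. By Lemma 3.3 and (3.3), we can choose $p$ so that $F_e-p\in\mathcal R^{s_1}$ for some $s_1>s$. Let $R_e$ be $F_e-p$ multiplied by a fixed cutoff that equals $1$ near $t=0$. Its Mellin transform is
$$\hat R_e(z)=\int R_e(t)|t|^{-z-1}dt,$$
where the integral is over the half-line of the family $e$. It is holomorphic for $\operatorname{Re}z<s_1$ and decays rapidly on vertical lines, uniformly in $j$. Define
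$$H_e(t)=\frac1{2\pi i}\int_{\operatorname{Re}z=s}\frac{(Q_z\hat R(z))_e}{(z+1)^2}\,t|t|^z\,dz\ \in\ \mathcal R^{s+1}. \tag{3.10}$$

**Lemma 3.5.** *Let $\eta=\frac1{5(s+2)}$, $n_0=2$ and $n_1=n_2=1$. Then*
$$A_e+\frac{n_eJ}{a_0}H_e\in\mathcal P+O(|t|^{s+1+\eta}).$$
*In particular, $A_e\in\mathcal P+O(|t|^{s+1})$.*

*Proof.* For a function $g$ write $g_\ell=\ell^{-2}g(\ell\,\cdot)$. Norms of rescaled functions are taken on a fixed annulus.

*Step 1: expansion of $\psi$.* The two profiles obtained by joining $F_0$ to $F_1$ and to $F_2$ are bounded in $C^s$. By Schauder estimates, $\psi$ is bounded in $C^{s+2}$ near the separatrix and away from the saddle. The same argument bounds $\psi_\ell$ in $C^{s+2}$, uniformly for small $\ell$. Set
$$\phi^0=\frac1{2\pi i}\int_{\operatorname{Re}z=s}\phi_{z,\hat R(z)}\,dz .$$
By Lemma 3.4 and Mellin inversion, $\Delta\phi^0=R_e(xy)$ on the quadrants, and $\|\phi^0_\ell\|_{C^{s+2}}\le C\ell^{2s}$.

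In the half-plane $x+y\ge0$, near the origin, both $R_e(\psi)$ and $R_e(xy)$ are compositions with the function obtained by joining $R_0$ to $R_1$. In the other half-plane the same is true with $R_2$. These joined functions have derivative $O(|t|^{s-1})$, and $\psi-xy=O(r^3)$. Hence
$$\Delta(\psi-\phi^0)=p(\psi-\phi^0)+O(r^{2s+1}).$$

We use the pointwise Schauder estimate [4]: if $w$ is bounded, $\lambda>0$ is not an integer, and $\Delta w$ is a polynomial plus $O(r^\lambda)$, then $w$ is a polynomial plus $O(r^{\lambda+2})$ in a smaller ball, with uniform bounds. Applying it finitely many times, we find bounded polynomials $P=xy+O(r^3)$ such that
$$\phi:=\psi-P=\phi^0+O(r^{2s+3}). \tag{3.11}$$

Now
$$\Delta\phi=[p(\psi)-p(P)]+[p(P)-\Delta P]+R_e(\psi).$$
The first bracket is $\phi$ times a polynomial in $\psi$ and $P$. The second is a polynomial, and it is $O(r^{2s})$ because $\phi=O(r^{2s+2})$ and the other terms are $O(r^{2s})$. The function $R_e(\ell^2\psi_\ell)$ is $O(\ell^{2s})$ in $C^s$. Schauder estimates on annuli give
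$$\|\phi_\ell\|_{C^{s+2}}\le C\ell^{2s}. \tag{3.12}$$

*Step 2: expansion of the areas.* Let $\chi$ be a cutoff that equals $1$ near the saddle and is supported in a sufficiently small fixed ball. By Lemma A.1, the contribution of $1-\chi$ to $A_e$ is bounded in $C^{s+2}$.

Decompose $\chi=\sum_\ell\chi_1(\cdot/\ell)$ over dyadic scales, with $\chi_1$ supported in an annulus. Let $\zeta_0=1$. For $e=1,2$, let $\zeta_e$ be smooth and homogeneous of degree zero, equal to $1$ on a conic neighborhood of quadrant $e$ and to $0$ on a conic neighborhood of the opposite quadrant. Put
$$I[g](\tau)=\int\chi_1\zeta_e\mathbf 1_{\{g<\tau\}}\,dx\,dy.$$
Up to a bounded constant, the contribution of $\chi$ to $A_e(t)$ is $J\sum_\ell\ell^2I[\psi_\ell](t/\ell^2)$. Define
$$E_\ell(\tau)=I[\psi_\ell](\tau)-I[P_\ell](\tau)+\int\chi_1\zeta_e\,\phi^0_\ell\,\delta(xy-\tau)\,dx\,dy .$$
By (3.12) and Lemma A.1, $\|E_\ell\|_{C^{s+2}}\le C\ell^{2s}$. We also have
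$$I[\psi_\ell]-I[P_\ell]=-\int_0^1\!\!\int\chi_1\zeta_e\,\phi_\ell\,\delta(P_\ell+\lambda\phi_\ell-\tau)\,dx\,dy\,d\lambda .$$
By (3.11), replacing the factor $\phi_\ell$ with $\phi^0_\ell$ costs $O(\ell^{2s+1})$. Replacing $P_\ell+\lambda\phi_\ell$ with $xy$ costs the same, since these functions differ by $O(\ell)$ in $C^2$. Thus $\|E_\ell\|_{L^\infty}\le C\ell^{2s+1}$. By interpolation,
$$\|E_\ell\|_{C^{s+3/2}}\le C\ell^{2s+\frac1{2(s+2)}},\qquad\|\ell^2E_\ell(\cdot/\ell^2)\|_{C^{s+1+\eta}}\le C\ell^{\frac1{2(s+2)}-2\eta}.$$
The last bound is summable over dyadic $\ell$. So the errors add up to a bounded polynomial plus $O(|t|^{s+1+\eta})$.

The terms $I[P_\ell]$ add up to an element of $\mathcal P+O(|t|^{s+2})$, by Lemma A.2. The remaining terms add up to $-J\langle\chi\phi^0\rangle$, summed over the $n_e$ quadrants of the family. By (3.8), this is $-n_eJH_e/a_0$ plus a bounded polynomial plus $O(|t|^{s+2})$. ∎

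### 3.4 Proof of Proposition 3.2

*Case I.* We first show that $s_*\ge N-1-\epsilon$. If not, choose $s$ as in Section 3.3 and a noninteger $s'$ with
$$s<s_*<s'<\min(s+\eta,\ N-1-\epsilon).$$
Let $K_e=\partial_t(t\partial_tH_e)$. By (3.10), it is the inverse Mellin transform of $(Q_z\hat R)_e$. Moving the contour slightly shows that $K_e\in\mathcal R^{\lambda}$ on the whole half-line for all $\lambda$ near $s$. Hence $\hat K=Q_z\hat R$ in a strip around $\operatorname{Re}z=s$.

By Lemma 3.5, (3.4) and (3.3), we have $K_e\in\mathcal P+\mathcal R^{s''}$ near $t=0$ for some $s''>s'$. So $\hat K$ continues meromorphically to $s\le\operatorname{Re}z<s''$, with poles only at integers. It decays rapidly on $\operatorname{Re}z=s'$, uniformly in $j$. The same is then true of $\hat R=Q_z^{-1}\hat K$.

For fixed $j$, the function $R_e$ is smooth up to $t=0$. Moving the contour in its inversion formula to $\operatorname{Re}z=s'$ produces its Taylor polynomial of degree less than $s'$. The remaining integral is $O(|t|^{s'})$, uniformly in $j$. By (3.2), the polynomial does not depend on $e$. It is bounded, because $R_e$ and the remainder are bounded on a fixed interval. Thus $s_*\ge s'$, a contradiction.

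We may therefore take $s\in(N-1-2\epsilon,\,N-1-\epsilon)$. Then $\eta>2\epsilon$, so $s+1+\eta>N$. By (3.7),
$$H_1-H_2=\frac{c_+}{2\pi i}\int_{\operatorname{Re}z=s}\frac{\hat R_1(z)-\hat R_2(z)}{(z+1)^2}\,t^{z+1}\,dz .$$
By (3.2), $R_1-R_2$ vanishes to infinite order at $0$. For fixed $j$ its Mellin transform is entire, and the contour can be moved arbitrarily far to the right. So $H_1-H_2$ also vanishes to infinite order.

It follows that the coefficient of $t^N$ in the expansion of $A_1-A_2$ comes only from the term of class $\mathcal P$ in Lemma 3.5. It is therefore bounded.

*Case II.* Let $q^A_e,b^A_e$ be the series in the expansion of $A_e$. By (3.5), as formal series,
$$q_e^A=q_e\circ G_e,\qquad b_e^A=b_e\circ G_e+q_e^A\log(G_e/t). \tag{3.13}$$
By Lemma 3.5, the coefficients of $q_e^A$ and $b_e^A$ of order less than $s_*+1$ are bounded. By Lemma A.2, $|(q_e^A)'(0)|\sim1$, and so $|q_e'(0)|\sim1$. The first identity then bounds the Taylor coefficients of $G_e$ of every order $k\le N$ with $k<s_*+1$.

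Suppose that $s_*\le N-1$. Choose a noninteger $s'\in(s_*,s_*+\frac12)$, and let $p$ be the common Taylor polynomial of the $G_e$ of degree $\lfloor s'\rfloor$. It is bounded, and $p(t)/t\sim1$ for small $t$. By Lemma 3.5 and (3.4),
$$B_e(G_e)-B_e(p)=A_e-B_e(p)\in\mathcal P+O(|t|^{s'}),$$
and we may take the part in $\mathcal P$ to have degree at most $\lfloor s'\rfloor$. For fixed $j$, the left side is $O(|t|^{\lfloor s'\rfloor+1}|\log|t||)$, so that part vanishes. Since $B_e'\ge c$, we get $G_e-p=O(|t|^{s'})$ uniformly in $j$. This contradicts the definition of $s_*$.

Hence $s_*>N-1$, and the coefficients of $q_e^A$, $b_e^A$ and $G_e$ are bounded up to order $N$. Since $q_e^A$ has no constant term, the second identity in (3.13) bounds the coefficients of $b_e$ up to order $N$. ∎

### 3.5 Conclusion of the proof of Theorem 1.6

We first check that area functions pass to smooth uniform limits.

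**Lemma 3.6.** *Let $f\in\mathcal M$ have a saddle with value $c$, and let $g\in\overline{\mathcal O(f)}$ be smooth. Then $g$ has a separatrix at level $c$. Up to exchanging the labels $1$ and $2$, its area functions agree with those of $f$ for small $|t|$.*

*Proof.* The functions $g$ and $f$ are equimeasurable, so $|\{|g-c'|<t\}|\le Ct|\log t|$ for every $c'$ and small $t$. Near a degenerate interior critical point with value $c'$, we would have $|g-c'|\le C(x^2+|y|^3)$ in suitable coordinates. This area would then be $\gtrsim t^{5/6}$. So the interior critical points of $g$ are nondegenerate. Also, $c$ is not a boundary value of $g$.

Choose $\delta$ so that $[c-5\delta,c+5\delta]$ contains no boundary value and no critical value of $f$ or $g$ other than $c$. Let $f_j\in\mathcal O(f)$ tend to $g$. For large $j$,
$$\{|g-c|<\delta\}\subset\{|f_j-c|<2\delta\}\subset\{|g-c|<3\delta\}\subset\{|f_j-c|<4\delta\}.$$
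The composition of two consecutive inclusions is a homotopy equivalence. So each inclusion induces an isomorphism in homology, component by component. Thus $\{g=c\}$ has exactly one component with first Betti number $2$. A component with $k\geq1$ saddles has Betti number $k+1$, so this one is a separatrix.

Apply the same argument to the sets $\{t_1<\pm(g-c)<t_2\}$, where $0<t_1<t_2<\delta$. Each annulus of $g$ next to this separatrix lies between two corresponding annuli of $f_j$, whose levels tend to $t_1,t_2$. So the areas agree. Now let $t_1\to0$. ∎

*Proof of Theorem 1.6.* For $f\in\mathcal M_\times$, consider the saddle with the smallest value $c$. We discard the nowhere dense set on which $c=0$.

Suppose that a smooth steady state has its stream function in $\overline{\mathcal O(f)}$. Normalize it and restrict it to a neighborhood of the separatrix given by Lemma 3.6. This gives a $\Lambda$-bounded steady separatrix for every large integer $\Lambda$.

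Suppose instead that its vorticity is in $\overline{\mathcal O(f)}$. Near the separatrix of $\omega$, and off the saddle $x_0$, we have $u=m\nabla^\perp\omega$ with $m$ constant on level curves. The three profiles of $m$ join across the loops, so $m$ is continuous at $x_0$ and constant on the separatrix. Differentiating at $x_0$ gives $c=m(x_0)\Delta\omega(x_0)$, so $m(x_0)\ne0$. A stream function exists near the separatrix, since $u$ has no flux through either loop. Again we obtain a $\Lambda$-bounded steady separatrix for large $\Lambda$, now with $|F_e'|\ge1/\Lambda$.

Fix one of the two cases and an integer $\Lambda$. Let $\mathcal E_\Lambda$ be the set of $f\in\mathcal M_\times$ whose area functions agree for $|t|\le\Lambda^{-2}$, up to labeling, with the functions $B_e$ of some $\Lambda$-bounded steady separatrix in that case. It suffices to show that $\mathcal E_\Lambda$ is nowhere dense.

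Suppose that it is dense in an open set. That set contains a $C^{N-1}$ ball in $\mathcal X$ around some $f$, with $N\ge4$. Near a regular point of the first loop, take area-preserving coordinates $(\sigma,\tau)$ in which the normalized $f$ equals $\tau$. Let $\beta$ be a bump function with integral $1$, and let $\chi$ be a cutoff equal to $1$ near $0$. With $\epsilon$ as in Proposition 3.2, define
$$g_j(t)=j^\epsilon t^N\chi(jt),\qquad\Psi_j(\sigma,\tau)=\big(\sigma,\ \tau+\beta(\sigma)g_j(\tau)\big),\qquad f_j=f\circ\Psi_j^{-1}.$$
Then $\|g_j\|_{C^{N-1}}\le Cj^{\epsilon-1}$, so $f_j\to f$ in $C^{N-1}$. Moreover $g_j\in\mathcal R^{N-\epsilon}$. The area functions of $f_j$ are those of $f$, with $g_j$ added for $e=0,1$ and nothing added for $e=2$.

For large $j$, choose $\tilde f_j\in\mathcal E_\Lambda$ very close to $f_j$ in $C^\infty$. By Lemmas A.1 and A.2 we can arrange the following for every $n\le j$: the area functions of $\tilde f_j$ and $f_j$ differ by $q\log|t|+b$, where $q$ has degree at most $n$ and coefficients at most $1$ in size, and $\|b\|_{C^n}\le1$.

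The steady separatrices associated with $\tilde f_j$ then satisfy all the hypotheses of Proposition 3.2. But the coefficient of $t^N$ in $b_1-b_2$ is $j^\epsilon+O(1)$. This is a contradiction. ∎

*Proof of Corollary 1.7.* Part (3) holds because the vorticity remains in $\mathcal O(f)$.

For part (2), both sets are invariant under area-preserving diffeomorphisms. Varying a smooth minimizer along compactly supported Hamiltonian flows shows that it solves (1.1), which Theorem 1.6 excludes.

For part (1), it suffices to show that the $f_j$ are equicontinuous, since the limit field then has a stream function in $\overline{\mathcal O(f)}$. Their Dirichlet integrals are bounded, and they are locally constant on $\partial\Omega$. By the Courant–Lebesgue lemma, for each $j$, each $x$ and small $\delta$ there is $r\in(\delta,\sqrt\delta)$ such that $f_j$ oscillates by at most $C|\log\delta|^{-1/2}$ on $\partial(B_r(x)\cap\Omega)$.

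A component of $\{\pm f_j>a\}$ on which $\pm f_j$ reaches $a+h$ has area $\gtrsim h^2$, because this holds for $f$. So the oscillation in $B_r(x)\cap\Omega$ exceeds the oscillation on its boundary by at most $Cr$. ∎

## Appendix A. Facts about level curves

Let $g$ be $C^2$ and put $Y=\nabla g/|\nabla g|^2$. On regular closed level curves across which $g$ increases outwards,
$$\frac d{dt}\oint\phi\,d\sigma=\oint\operatorname{div}(\phi Y)\,d\sigma,\qquad\frac d{d\lambda}a[g+\lambda\phi](t)\Big|_{\lambda=0}=-\oint\phi\,d\sigma. \tag{A.1}$$
The first formula follows from the divergence theorem and the coarea formula. The second holds because the curve moves with normal velocity $-\phi/|\nabla g|$. If $g$ decreases outwards, only the second formula changes sign.

**Lemma A.1.** *Let $m\in C_c^\infty$ and $\lambda\ge2$. Suppose that $|\nabla g|\ge c$ near the support of $m$, and put $I[g](\tau)=\int m\,\mathbf 1_{\{g<\tau\}}$.*

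1. *The $C^\lambda$ norm of $I[g]$ is bounded in terms of $m$, $c$ and $\|g\|_{C^\lambda}$.*
2. *If $g$ ranges over a bounded subset of $C^\infty$ and $\|w\|_{C^\lambda}$ is small, then $\|I[g+w]-I[g]\|_{C^\lambda}\le C\|w\|_{C^\lambda}$.*

*Proof.* After a partition of unity and a rotation, the level curves are graphs $x_2=h(x_1,\tau)$ with $h$ bounded in $C^\lambda$. Then $I[g](\tau)=\int\Xi(x_1,h(x_1,\tau))\,dx_1$, where $\Xi$ is a primitive of $m$ in $x_2$. This proves (1).

For (2), use smooth coordinates in which $g=x_2$. The level curves of $g+w$ satisfy $h=\tau-w(x_1,h)$, so $\|h-\tau\|_{C^\lambda}\le C\|w\|_{C^\lambda}$. Since $\Xi$ is smooth, the estimate follows. ∎

The next expansion is classical [10, 16]. We include the argument because we need its dependence on the function.

**Lemma A.2.** *Let $g$ be smooth, with a nondegenerate saddle at $0$ and $g(0)=0$. Let $\chi$ be a cutoff with small support that equals $1$ near $0$. For every $n\geq1$, the integral of $\chi$ over the part of one sector between the levels $0$ and $t$ equals*
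$$q(t)\log|t|+b(t).$$
*Here $q$ is a polynomial of degree at most $n$, and $b$ is $C^n$ up to $t=0$. Both depend continuously on $g\in C^\infty$. Moreover, $q(0)=b(0)=0$ and $|q'(0)|=|\det D^2g(0)|^{-1/2}$.*

*Proof.* The Morse lemma gives coordinates, depending continuously on $g$, in which $g=xy$. We may assume that the sector is $x,y>0$. The $t$-derivative of the integral is $\int_0^\infty m(x,t/x)\,dx/x$, where $m\in C_c^\infty$ and $m(0)=|\det D^2g(0)|^{-1/2}$.

Write $m$ as a Taylor polynomial times a product of cutoffs in $x$ and $y$, plus a remainder that vanishes to order $L>2n$. For small $t$, the monomial $x^iy^k$ contributes a combination of $t^i$ and $t^k$, together with $-t^k\log t$ when $i=k$. The part of the remainder at dyadic distance $\ell$ from the origin contributes a function with $C^n$ norm $O(\ell^{L-2n})$. These bounds are summable. Integration in $t$ completes the proof. ∎

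## References

[1] V. I. Arnold, Sur la géométrie différentielle des groupes de Lie de dimension infinie et ses applications à l'hydrodynamique des fluides parfaits, *Ann. Inst. Fourier* 16 (1966).

[2] V. I. Arnold, The asymptotic Hopf invariant and its applications (1974), translated in *Selecta Math. Soviet.* 5 (1986).

[3] V. I. Arnold and B. Khesin, *Topological Methods in Hydrodynamics*, Springer, 1998.

[4] A. P. Calderón and A. Zygmund, Local properties of solutions of elliptic partial differential equations, *Studia Math.* 20 (1961).

[5] A. Choffrut and V. Šverák, Local structure of the set of steady-state solutions to the 2D incompressible Euler equations, *Geom. Funct. Anal.* 22 (2012).

[6] Y. Colin de Verdière and J. Vey, Le lemme de Morse isochore, *Topology* 18 (1979).

[7] A. Constantin and J. Escher, Analyticity of periodic traveling free surface water waves with vorticity, *Ann. of Math.* 173 (2011).

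[8] P. Constantin, T. D. Drivas and D. Ginsberg, Flexibility and rigidity in steady fluid motion, *Comm. Math. Phys.* 385 (2021).

[9] A. Danielski and A. Shnirelman, Analytic structure of stationary flows of an ideal fluid with a stagnation point, preprint.

[10] J.-P. Dufour, P. Molino and A. Toulet, Classification des systèmes intégrables en dimension 2 et invariants des modèles de Fomenko, *C. R. Acad. Sci. Paris* 318 (1994).

[11] T. M. Elgindi and Y. Huang, On the flexibility of 2D Euler steady states, arXiv:2604.12962.

[12] A. Enciso, A. J. Fernández and M. Nualart, Isolated yet highly unstable 2D Euler equilibria, arXiv:2611.09444.

[13] A. Enciso and D. Peralta-Salas, Obstructions to topological relaxation for generic magnetic fields, *Arch. Ration. Mech. Anal.* 249 (2025).

[14] V. L. Ginzburg and B. Khesin, Steady fluid flows and symplectic geometry, *J. Geom. Phys.* 14 (1994).

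[15] A. Izosimov and B. Khesin, Characterization of steady solutions to the 2D Euler equation, *Int. Math. Res. Not.* 2017, no. 24.

[16] A. Izosimov, B. Khesin and M. Mousavi, Coadjoint orbits of symplectic diffeomorphisms of surfaces and ideal hydrodynamics, *Ann. Inst. Fourier* 66 (2016).

[17] V. A. Kondrat'ev, Boundary value problems for elliptic equations in domains with conical or angular points, *Trudy Moskov. Mat. Obšč.* 16 (1967).

[18] P. Laurence and E. Stredulinsky, Two-dimensional magnetohydrodynamic equilibria with prescribed topology, *Comm. Pure Appl. Math.* 53 (2000).

[19] H. K. Moffatt, Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology. Part 1, *J. Fluid Mech.* 159 (1985).

[20] J. Mossino and R. Temam, Directional derivative of the increasing rearrangement mapping and application to a queer differential equation in plasma physics, *Duke Math. J.* 48 (1981).

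[21] N. Nadirashvili, On stationary solutions of two-dimensional Euler equation, *Arch. Ration. Mech. Anal.* 209 (2013).

[22] E. N. Parker, Topological dissipation and the small-scale fields in turbulent gases, *Astrophys. J.* 174 (1972).

[23] D. Pfefferlé, L. Noakes and Y. Zhou, Rigidity of MHD equilibria to smooth incompressible ideal motion near resonant surfaces, arXiv:1910.01767.

[24] S. I. Syrovatskii, Formation of current sheets in a plasma with a frozen-in strong magnetic field, *Soviet Phys. JETP* 33 (1971).
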